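# Word balls in higher rank lattices do not concentrate on subvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be an irreducible lattice in a centre-free semisimple real Lie group of higher rank. Suppose that Γ is cocompact or that the real rank is two; SL₃(ℤ) is an example. We prove that, for every finite generating set, every proper algebraic subvariety contains an exponentially small proportion of the word ball. The same holds for finitely generated Zariski dense subgroups of Γ. In particular, irreducible matrices are exponentially generic in every Cayley graph of SL₃(ℤ), and the degree of commutativity conjecture of Antolín, Martino and Ventura holds for all these groups.

## 1. Introduction

### The problem and previous results

Does a typical element of a Zariski dense group avoid a given proper subvariety? For example, does a typical element of $\mathrm{SL}_3(\mathbb Z)$ have irreducible characteristic polynomial?

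For random walks the answer is yes, by work of Rivin [R1], Aoun [Ao] and Lubotzky–Meiri [LM]. Becker and Breuillard [BB] obtained an exponential rate that is uniform in the group and the subvariety.

We study the uniform measure on a ball in the Cayley graph. Random walk estimates do not transfer directly to this measure, because different elements are represented by very different numbers of words; see [R2, §6]. The known results for arbitrary generating sets rely on negative curvature:

* Gekhtman–Taylor–Tiozzo [GTT] and Cantrell–Sert [CS] treat actions and linear representations of hyperbolic groups.
* Yang [Y] proves genericity of contracting elements in groups with a strongly contracting element.
* Choi [C1, C2] proves the counting form of Farb's conjecture that pseudo-Anosov classes are generic, and genericity of Morse elements in acylindrically hyperbolic groups.

None of these applies to irreducible higher rank lattices. For lattices with property (T), Skenderi and Yehuda [SY] construct a *special* generating set for which all infinite index subgroups have uniformly smaller growth rate. To my knowledge, the question above was open, for arbitrary generating sets, for every irreducible higher rank lattice, even without a rate of decay.

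### Results

Throughout, $\mathbf G\subset \mathrm{SL}_d$ is a connected semisimple $\mathbb Q$-group whose rational Lie algebra $\mathfrak g_{\mathbb Q}$ is simple, and $r$ is its real rank. The group $\Gamma<\mathbf G(\mathbb Z)$ is finitely generated and Zariski dense, and $S$ is any finite symmetric generating set. Let $B_n$ and $\Sigma_n$ be the ball and sphere of radius $n$, and put $\omega=\lim|B_n|^{1/n}$. The Tits alternative and submultiplicativity give
$$\omega>1,\qquad |B_n|\ge|\Sigma_n|\ge\omega^n .$$

**Theorem A.** *Suppose that $\mathbf G$ is $\mathbb Q$-anisotropic or that $r\le2$. For every $D$ there are $C,c>0$ such that*
$$|\{g\in B_n: f(g)=0\}|\le Ce^{-cn}|B_n|$$
*for all $n$ and all complex polynomials $f$ of degree at most $D$ in the matrix entries that do not vanish identically on $\mathbf G$.*

Consider an irreducible lattice in a connected semisimple real Lie group of rank at least two, with trivial centre and no compact factors. By Margulis's arithmeticity theorem [M], it is isomorphic to a finite index subgroup of some such $\mathbf G(\mathbb Z)$, with the same real rank. It is finitely generated and Zariski dense. If it is cocompact, then $\mathbf G$ is anisotropic by Godement's criterion. So Theorem A covers all these lattices that are cocompact or of rank two. It also applies directly to $\mathrm{Sp}_4(\mathbb Z)$, and to the finitely generated thin subgroups of all these groups.

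**Corollary B.** *Under the hypotheses of Theorem A:*

1. *All but an exponentially small proportion of the elements of $B_n$ are regular semisimple and of infinite order. If $\mathbf G=\mathrm{SL}_3$, the same is true of having irreducible characteristic polynomial.*
2. *There are $C,c>0$ such that $|\Lambda\cap B_n|\le Ce^{-cn}|B_n|$ for every subgroup $\Lambda<\Gamma$ that is not Zariski dense.*
3. *A nontrivial word in $k$ letters equals the identity on an exponentially small proportion of $B_n^k$.*
4. *All but an exponentially small proportion of the pairs in $B_n^2$ generate a Zariski dense subgroup.*

Antolín, Martino and Ventura [AMV] conjectured that, in any group of exponential growth, the proportion of commuting pairs in $B_n^2$ tends to zero. Part 3 proves this for our groups.

I do not settle the problem for non-uniform lattices of rank at least three, such as $\mathrm{SL}_4(\mathbb Z)$. For these, the proof reduces it to parabolic subgroups. Call a sequence *rapidly decreasing* if it is $O(n^{-J})$ for every $J$.

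**Theorem C.** *In any rank, the conclusion of Theorem A is equivalent to the following condition.*

**(P)** *The sequence $\omega^{-n}|\mathbf Q\gamma\cap\Sigma_n|$ is rapidly decreasing, uniformly over $\gamma\in\Gamma$ and proper parabolic $\mathbb Q$-subgroups $\mathbf Q<\mathbf G$.*

Condition (P) is vacuous when $\mathbf G$ is anisotropic.

### Method

We follow the strategy by which Kim and Oh [KO], extending Edwards–Lee–Oh [ELO], show that Patterson–Sullivan measures of Anosov groups give zero mass to subvarieties. They take a subvariety of minimal dimension with positive mass. Its translates either coincide or have negligible intersection, so ergodicity forces its stabilizer to be large. This contradicts the proper discontinuity of the stabilizer away from the subvariety.

Here neither ergodicity nor a convergence action is available, and we replace both by counting. Minimality shows that a typical geodesic ending in the subvariety keeps a certain integer vector small. We insert a few generic letters into the geodesic, and the vector lets us almost recover their positions from the product. This produces more elements than a ball can hold. The result is rapid decay (§5), which a spectral argument improves to exponential decay (§6).

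Inserting letters to prove genericity is used in negative curvature by Yang [Y] and Choi [C1]. Putting products in general position with a fixed finite set goes back to Abels–Margulis–Soifer [AMS] and Quint [Q]. Comparing growth with spectral radii of sphere averages is an idea used in [CDS]. The main new ingredient is the recovery of the insertion points in higher rank (§§3–4).

## 2. Preliminaries

Implied constants may depend on $\mathbf G,\Gamma,S$ and the representations in use.

Let $G=\mathbf G(\mathbb R)$, with Lie algebra $\mathfrak g$. Fix a Cartan decomposition $G=K\exp(\mathfrak a^+)K$, with Cartan projection $\mu$ and simple restricted roots $\Pi$. Thus $\dim\mathfrak a=r$ and $\|\mu(x)\|=O(|x|)$, where $|x|$ is word length. Let $P$ be the minimal parabolic subgroup given by the positive roots, and $N^-$ the opposite unipotent subgroup.

The map $N^-\to G/P$ is an isomorphism onto a Zariski open subset. The Lie algebra $\mathfrak n^-$ is generated by the root spaces $\mathfrak g_{-\alpha}$, $\alpha\in\Pi$. Hence the ideal of $\mathfrak n^-$ generated by one $\mathfrak g_{-\alpha}$ is the nilradical of a proper parabolic subalgebra.

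For each $x\in\Gamma$ we fix a factorization
$$x=\kappa_x\,\nu_x\,e^{\mu(x)}\,b_x, \tag{1}$$
where $\kappa_x$ lies in a fixed finite subset of $K$, $\nu_x$ in a fixed compact subset of $N^-$, and $b_x$ in a fixed compact set $\mathcal C\subset G$. To obtain it, write $x=ke^{\mu(x)}k'$. Finitely many translates of $N^-P$ cover $K$, so $k=\kappa\nu p$ with $\nu\in N^-$ and $p\in P$ bounded. Then $b_x=e^{-\mu(x)}pe^{\mu(x)}k'$ is bounded.

We use three standard facts. Orthogonal complements in $\mathfrak g$ refer to the Killing form.

**(F1)** If $\mathfrak l$ is the Lie algebra of an algebraic subgroup, then $\mathfrak l\cap\mathfrak l^\perp$ is the Lie algebra of its unipotent radical.

**(F2)** If a connected unipotent subgroup equals the unipotent radical of its normalizer, then that normalizer is parabolic (Borel–Tits [BT]).

**(F3)** Suppose a real representation $W$ is generated by a line stable under a parabolic subgroup. Then $W$ is irreducible, its lowest restricted weight space $W_{\chi_0}$ is a line, and $W_{\chi_0}$ is exactly the space of vectors killed by $\mathfrak n^-$.

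In each $\mathbb Q$-representation $W$ we fix a $\Gamma$-invariant lattice $W_{\mathbb Z}$ and a Euclidean norm. If $W$ is nontrivial, its kernel is finite, because $\mathfrak g_{\mathbb Q}$ is simple. In that case its restricted weights span $\mathfrak a^*$, and
$$|\{\gamma\in\Gamma:\|\gamma\|_W\le e^T\}|\le e^{O(T)}\qquad(T\ge1). \tag{2}$$

For a rational subspace $\mathfrak v\subset\mathfrak g$ with normalizer $\mathfrak l$, put
$$\Phi(\mathfrak v)=\mathfrak l\cap\mathfrak l^\perp .$$

## 3. Inserting a letter and finding it again

Let $W$ be a real algebraic representation of $\mathbf G$. Write $v_\chi$ for the component of $v\in W$ of restricted weight $\chi$. Fix a compact neighbourhood $\Omega_0$ of the identity in $N^-$, and define seminorms
$$q_\chi(v)=\sup_{\nu\in\Omega_0}\|(\nu^{-1}v)_\chi\| .$$
Thus $q_\chi(v)=0$ exactly when every vector of the $\mathfrak n^-$-module generated by $v$ has zero $\chi$-component.

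**Lemma 3.1.** *There are a finite set $F\subset\Gamma$, a compact set $\Omega\subset N^-$ and $c_0>0$ with the following property. For all $b\in\mathcal C$, $\eta\in G/P$ and $w\in W$, there are $t\in F$ and $\nu\in\Omega$ such that*
$$bt\eta=\nu P,\qquad \|(\nu^{-1}w)_\chi\|\ge c_0\,q_\chi(w)\ \text{ for all }\chi .$$

*Proof.* The functions $\nu\mapsto\|(\nu^{-1}w)_\chi\|^2$ lie in a fixed finite dimensional space $\mathcal P$ of polynomials on $N^-$. Give $\mathcal P$ the supremum norm over $\Omega_0$. Consider the compact space of tuples $(b,\eta,(f_\chi))$, with one unit vector $f_\chi\in\mathcal P$ for each weight.

For a given tuple, the condition "$bt\eta=\nu P$ for some $\nu\in N^-$ with all $f_\chi(\nu)\ne0$" is a nonempty Zariski open condition on $t$. So it holds for some $t\in\Gamma$. The same $t$ works for all nearby tuples, with $\nu$ bounded and the $|f_\chi(\nu)|$ bounded below. Take a finite subcover. The lemma follows by scaling, since zero polynomials impose no condition. ∎

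For $x,y\in\Gamma$ and $v\in W$, let $t(x,v,y)\in F$ be an element given by the lemma for $b=b_x$, $\eta=yP$ and $w=b_xv$.

**Definition.** Let $R\ge1$. A pair $(x,v)\in\Gamma\times W$ is *$R$-readable* if $\|v\|\le e^R$ and the set
$$\{\chi: q_\chi(b_xv)\ge e^{-R}\}\ \cup\ \{\alpha\in\Pi:\alpha(\mu(x))\le R\} \tag{3}$$
spans $\mathfrak a^*$.

**Proposition 3.2.** *There is $C_0$ such that the following holds for all $z\in\Gamma$ and $u\in W$. Among the pairs $(x,y)\in\Gamma^2$ satisfying*
$$z=x\;t(x,x^{-1}u,y)\;y,$$

*(a) at most $C_0(n+1)^r$ have $|x|\le n$;*

*(b) at most $C_0R^r$ are such that $(x,x^{-1}u)$ is $R$-readable.*

*Proof.* Each $x$ occurs in at most $|F|$ pairs. At the cost of a bounded factor, we may fix $\kappa_x=\kappa$.

Put $v=x^{-1}u$, and let $\nu\in\Omega$ be given by Lemma 3.1, so that $b_xtyP=\nu P$. By (1), $zP=\zeta P$, where
$$\zeta=\kappa\,\nu_x\,e^{\mu(x)}\nu e^{-\mu(x)}\in\kappa N^- .$$
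Since $N^-\to G/P$ is injective, $\zeta$ depends only on $z$ and $\kappa$. Moreover,
$$x=\zeta\,e^{\mu(x)}\,\nu^{-1}b_x . \tag{4}$$
If $\mu(x)$ is confined to a unit ball, then (4) confines $x$ to a left translate of a fixed compact set. As $\Gamma$ is discrete, this leaves $O(1)$ choices for $x$. Part (a) follows.

For (b), we may also fix the two sets in (3), again at the cost of a bounded factor. Put $w=\nu^{-1}b_xv$. By (4),
$$(\zeta^{-1}u)_\chi=e^{\chi(\mu(x))}w_\chi .$$
For $\chi$ in the first set we have $c_0e^{-R}\le\|w_\chi\|\ll e^R$, and hence
$$\chi(\mu(x))=\log\|(\zeta^{-1}u)_\chi\|+O(R).$$
For $\alpha$ in the second set we have $0\le\alpha(\mu(x))\le R$. These linear forms span $\mathfrak a^*$. So $\mu(x)$ lies in a fixed ball of radius $O(R)$, which is covered by $O(R^r)$ unit balls. ∎

Put $\tau=\max_{t\in F}|t|$. Part (a), with $u=0$, gives
$$|B_n||B_m|\le C_0(n+1)^r|B_{n+m+\tau}| .$$
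By induction, $|B_{k(n+\tau)}|\ge\big(|B_n|/(C_0(n+1)^r)\big)^k$. Taking $k$-th roots and letting $k\to\infty$, we obtain
$$\omega^n\le|\Sigma_n|\le|B_n|\ll(n+1)^r\omega^n . \tag{5}$$

## 4. Two sources of readable pairs

We use the elementary fact that a seminorm on a finite dimensional space is comparable to the distance to its kernel.

**Lemma 4.1.** *Let $\mathfrak h$ be a nonzero proper rational subspace of $\mathfrak g$ with $\Phi(\mathfrak h)=0$. Let $W=\bigwedge^{\dim\mathfrak h}\mathfrak g$, and let $v\in W_{\mathbb Z}$ span the line $\bigwedge^{\dim\mathfrak h}\mathfrak h$. If $\|v\|\le e^T$ with $T\ge1$, then $(x,v)$ is $O(T)$-readable for every $x\in\Gamma$. The implied constant does not depend on $\mathfrak h$.*

*Proof.* Let $\mathcal B\subset W_{\mathbb C}$ be the set of vectors killed by the nilradical of some proper parabolic subalgebra of $\mathfrak g_{\mathbb C}$. It is $G$-invariant. It is Zariski closed, because the parabolic subalgebras form finitely many projective varieties. It is invariant under $\mathrm{Aut}(\mathbb C)$, so it is the zero set of finitely many integer polynomials.

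*The vector $v$ is not in $\mathcal B$.* Let $\mathfrak l$ be the normalizer of $\mathfrak h$, and let $\mathfrak m=\mathfrak l^\perp$. Since $\mathfrak g_{\mathbb Q}$ is simple, $\mathfrak l\ne\mathfrak g$. We have $\mathfrak g=\mathfrak l\oplus\mathfrak m$ and $[\mathfrak l,\mathfrak m]\subset\mathfrak m$. Hence $\{X\in\mathfrak l:[X,\mathfrak m]=0\}$ is a proper rational ideal of $\mathfrak g$, so it is zero.

Suppose that the nilradical $\mathfrak u$ of a parabolic subalgebra $\mathfrak q$ kills $v$. Then $\mathfrak u\subset\mathfrak l_{\mathbb C}$, so $\mathfrak m_{\mathbb C}\subset\mathfrak u^\perp=\mathfrak q$. It follows that $[\mathfrak u,\mathfrak m_{\mathbb C}]\subset\mathfrak u\cap\mathfrak m_{\mathbb C}=0$. Thus $\mathfrak u=0$, and $\mathfrak q$ is not proper.

One of the integer polynomials defining $\mathcal B$ therefore has absolute value at least $1$ at $v$. Its gradient is $e^{O(T)}$ on the unit ball around $v$. Since $b_x$ is bounded,
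$$\operatorname{dist}(b_xv,\mathcal B)\gg\operatorname{dist}(v,\mathcal B)\ge e^{-O(T)} . \tag{6}$$

*If a set $\Psi$ of weights does not span $\mathfrak a^*$, then the kernel of $\max_{\chi\notin\Psi}q_\chi$ lies in $\mathcal B$.* Choose $0\ne Y\in\mathfrak a$ annihilated by $\Psi$, and $\alpha\in\Pi$ with $\alpha(Y)\ne0$. Let $w$ lie in the kernel, and let $M$ be the $\mathfrak n^-$-module it generates. Then $Y$ kills $M$. For $X\in\mathfrak g_{-\alpha}$, the operator $[Y,X]=-\alpha(Y)X$ therefore kills $M$ too. Hence $M$ is killed by the ideal of $\mathfrak n^-$ generated by $\mathfrak g_{-\alpha}$, and $w\in\mathcal B$.

By (6), there is a constant $C$ such that $\max_{\chi\notin\Psi}q_\chi(b_xv)\ge e^{-CT}$ for every non-spanning $\Psi$. So the set $\{\chi:q_\chi(b_xv)\ge e^{-CT}\}$ spans. ∎

The next lemma is needed only when $\mathbf G$ is isotropic.

**Lemma 4.2.** *Suppose $r\le2$, and let $W$ be a nontrivial $\mathbb Q$-representation as in (F3). Let $s_1,\dots,s_L\in S$ and $0\ne v_0\in W_{\mathbb Z}$. Put $x_j=s_1\cdots s_j$ and $v_j=x_j^{-1}v_0$. Assume that $\|v_j\|\le e^T$ for $0\le j\le L$, where $T\ge\log(L+2)$. Then $(x_j,v_j)$ is $O(T)$-readable for at least*
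$$c\log\|x_L^{-1}\|_W-O(T)$$
*indices $j\in[1,L]$, where $c>0$ is a constant.*

*Proof.* Let $\pi_j$ be the orthogonal projection onto $v_j^\perp$, and put $\phi_j=\|\pi_jx_j^{-1}\|$, so that $\phi_0=1$. Let $M\ge2$ bound the norms of the generators. Since $s_j^{-1}v_{j-1}=v_j$, we have $\phi_j\le M\phi_{j-1}$.

For a unit vector $w$, write $x_j^{-1}w=a_jv_j+\pi_jx_j^{-1}w$. We also have
$$x_j^{-1}w=a_{j-1}v_j+s_j^{-1}\pi_{j-1}x_{j-1}^{-1}w ,$$
so $|a_j-a_{j-1}|\,\|v_j\|\le M\phi_{j-1}$. Nonzero lattice vectors have norm bounded below. Summing over $j$ gives
$$\|x_j^{-1}\|\le e^{O(T)}\max_{i\le j}\phi_i . \tag{7}$$

Call $j\ge1$ a *record* if $\phi_j>\phi_i$ for all $i<j$. Each record multiplies the running maximum by at most $M$. By (7), there are at least $\log_M\|x_L^{-1}\|-O(T)$ records. We show that $(x,v)=(x_j,v_j)$ is $O(T)$-readable at every record.

Put $\varepsilon=\max_{\alpha\in\Pi}e^{-\alpha(\mu(x))}$. Let $\mathrm{pr}$ be the weight projection onto the line $W_{\chi_0}$, and let $w_0$ be a unit vector in that line. As operators on $W$,
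$$e^{-\mu(x)}=e^{-\chi_0(\mu(x))}\big(\mathrm{pr}+O(\varepsilon)\big).$$
By (1), $\|x^{-1}\|\asymp e^{-\chi_0(\mu(x))}$ and
$$\phi_j\ll\|x^{-1}\|\,\big(\|\pi_jb_x^{-1}w_0\|+\varepsilon\big).$$
Also,
$$\|\pi_jb_x^{-1}w_0\|=\frac{\|v\wedge b_x^{-1}w_0\|}{\|v\|}\ll\|b_xv\wedge w_0\|=\operatorname{dist}(b_xv,W_{\chi_0}).$$
At a record, (7) therefore gives
$$\operatorname{dist}(b_xv,W_{\chi_0})+\varepsilon\ge e^{-O(T)} . \tag{8}$$

By (F3), any nonzero weight vector is carried to a nonzero vector of $W_{\chi_0}$ by a product of negative simple root vectors. Hence $q_{\chi_0}$ is a norm. Omitting the last root vector applied shows that the kernel of $\max_{\alpha\in\Pi}q_{\chi_0+\alpha}$ lies in $W_{\chi_0}$. Thus $q_{\chi_0}(b_xv)\gg1$, and by (8) some $\alpha\in\Pi$ satisfies
$$q_{\chi_0+\alpha}(b_xv)\ge e^{-O(T)}\quad\text{or}\quad\alpha(\mu(x))=O(T).$$

It remains to check that $\chi_0$ and $\alpha$ span $\mathfrak a^*$. The weights of $W$ span $\mathfrak a^*$ and lie in the convex hull of the Weyl orbit of $\chi_0$. In particular $\chi_0\ne0$, which settles $r=1$.

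Let $\Pi=\{\alpha,\beta\}$ and suppose $\chi_0\in\mathbb R\alpha$. Since $-\chi_0$ is dominant, so is $\alpha$, and this forces $\alpha\perp\beta$. The Weyl orbit of $\chi_0$ then lies in $\mathbb R\alpha$, a contradiction. ∎

## 5. Rapid decay

Let $\rho$ be a $\mathbb Q$-representation of $\mathbf G$, in a basis in which $\rho(\Gamma)$ consists of integer matrices. Let $\mathcal M$ be the $\mathbb Q$-span of $\rho(\Gamma)$. For a subspace $E\subset\mathcal M$, write $xEz$ for $\rho(x)E\rho(z)$. Put
$$\Gamma_E=\{g\in\Gamma:\rho(g)\in E\},\qquad p_\delta(n)=\omega^{-n}\max_{\dim E\le\delta}|\Gamma_E\cap\Sigma_n| .$$
If $E$ is proper and $\Gamma_E\ne\emptyset$, then $E$ is not invariant under left multiplication by $\Gamma$.

**Proposition 5.1.** *Assume (P) or $r\le2$. Then $p_\delta$ is rapidly decreasing for every $\delta<\dim\mathcal M$.*

*Proof.* We have $p_0=0$. Suppose that $\delta<\dim\mathcal M$ is the least dimension for which the claim fails. Then $p_{\delta-1}$ is rapidly decreasing. For some fixed $J$ and infinitely many $n$, there is a subspace $E$, depending on $n$, with $\dim E\le\delta$ and
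$$A:=\Gamma_E\cap\Sigma_n,\qquad |A|\ge n^{-J}\omega^n .$$
We consider large $n$ in this sequence. No implied constant depends on $n$ or $E$.

**Step 1: the stabilizer of $E$ is large.** Let $\Lambda=\{\gamma\in\Gamma:\gamma E=E\}$. Put $n_1=\lfloor n/2\rfloor$, $n_2=n-n_1$, and $\Delta=\max_{\gamma\in\Gamma}|\Lambda\gamma\cap\Sigma_{n_1}|$.

For $x\in\Sigma_{n_1}$ let $Y_x=\Gamma_{x^{-1}E}\cap\Sigma_{n_2}$. Then $|A|\le\sum_x|Y_x|$. If $x'\notin\Lambda x$, the space $x^{-1}E\cap x'^{-1}E$ has dimension less than $\delta$, so $|Y_x\cap Y_{x'}|\le p_{\delta-1}(n_2)\omega^{n_2}$. By Cauchy–Schwarz and (5),
$$|A|^2\le|\Sigma_{n_2}|\sum_{x,x'}|Y_x\cap Y_{x'}|\ll n^{3r}\omega^{2n}\big(p_{\delta-1}(n_2)+\Delta\,\omega^{-n_1}\big).$$
Therefore
$$\Delta\gg n^{-2J-3r}\omega^{n_1}. \tag{9}$$

Finite subgroups of $\mathrm{SL}_d(\mathbb Z)$ have bounded order, so $\Lambda$ is infinite. The stabilizer of $E$ in $\mathbf G$ thus has nonzero Lie algebra
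$$\mathfrak h=\mathfrak h(E):=\{X\in\mathfrak g_{\mathbb Q}:d\rho(X)E\subset E\}.$$
It is proper, because $E$ is not $\Gamma$-invariant.

**Step 2: $\mathfrak h$ stays small along most geodesics.** Put $\ell=\lceil n^{1/(4r)}\rceil$. Call a rational subspace *small* if it is spanned by integer vectors of norm $e^{O(\ell)}$. By Cramer's rule, a linear system in a bounded number of variables with integer coefficients of size $e^{O(\ell)}$ has a small solution space. Hence the operations $E'\mapsto\mathfrak h(E')$ and $\mathfrak v\mapsto\Phi(\mathfrak v)$ preserve smallness, with a larger implied constant.

Fix a geodesic word for each $g\in A$, and let $g_i$ be its prefix of length $i$. For $0\le i\le n/2$, split this word as $g=xyz$, with $x=g_i$ and $|y|=\ell$. Then $y$ belongs to
$$Y(x,z)=\Gamma_{x^{-1}Ez^{-1}}\cap\Sigma_\ell .$$
If $\rho(Y(x,z))$ does not span $x^{-1}Ez^{-1}$, then $|Y(x,z)|\le p_{\delta-1}(\ell)\omega^\ell$. Sum over $i$, $x$ and $z$, using (5). The number of $g\in A$ for which this happens at some $i$ is
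$$O\big(n^{2r+1}p_{\delta-1}(\ell)\,\omega^n\big)=o(|A|).$$

Discard these $g$. For all remaining $g$ and all $i\le n/2$, the space $x^{-1}Ez^{-1}$ is small. Hence so is
$$\mathfrak h(x^{-1}Ez^{-1})=\mathrm{Ad}(g_i^{-1})\mathfrak h .$$

**Step 3: there are many readable cuts.** Put $L=\lfloor\sqrt n\rfloor$. We find a representation $W$ from a fixed finite list, a vector $u\in W$, a number $R=O(\ell)$, and a set $A'\subset A$ with $|A'|\ge|A|/2$, such that the following holds for a constant $c_1>0$.

> **(∗)** For every $g\in A'$ and $0\le i\le n/2-L$, at least $c_1L$ indices $j\in(i,i+L]$ make $(g_i^{-1}g_j,\ g_j^{-1}u)$ an $R$-readable pair.

*Case 1: $\Phi(\mathfrak h)=0$.* Let $W=\bigwedge^{\dim\mathfrak h}\mathfrak g$, and let $u$ be a primitive integer vector representing $\mathfrak h$. Then $g_j^{-1}u$ is a primitive vector representing the small space $\mathrm{Ad}(g_j^{-1})\mathfrak h$. So $\|g_j^{-1}u\|\le e^{O(\ell)}$. By Lemma 4.1, every index $j$ works.

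*Case 2: $\Phi(\mathfrak h)\ne0$.* A connected unipotent group lies in the unipotent radical of its normalizer. By (F1), the sequence $\Phi(\mathfrak h),\Phi^2(\mathfrak h),\dots$ is therefore increasing. It stabilizes at $\mathfrak u=\Phi^{\dim\mathfrak g}(\mathfrak h)$. By (F2), $\mathfrak u$ is the nilradical of a proper parabolic $\mathbb Q$-subgroup $\mathbf Q$, namely its normalizer.

The group $\Lambda$ normalizes $\mathfrak h$, hence $\mathfrak u$, so $\Lambda\subset\mathbf Q$. For large $n$, (9) is incompatible with (P). We may therefore assume $r\le2$.

Let $u\in\bigwedge^{\dim\mathfrak u}\mathfrak g$ be a primitive integer vector representing $\mathfrak u$, and let $W$ be the subrepresentation it generates. This is a nontrivial $\mathbb Q$-representation as in (F3). It depends only on the complex conjugacy class of $\mathbf Q$, so there are finitely many possibilities. The map $\Phi$ commutes with $\mathrm{Ad}\,\Gamma$ and preserves smallness. Hence $\|g_j^{-1}u\|\le e^{O(\ell)}$ for $j\le n/2$.

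By (2), there is $c_2>0$ such that at most $\omega^{L/2}$ elements $\gamma\in\Gamma$ satisfy $\|\gamma^{-1}\|_W\le e^{c_2L}$. By (5), the number of $g\in A$ whose geodesic word has such an element as a subword of length $L$ is
$$O(n^{2r+1}\omega^{n-L/2})=o(|A|).$$
Discard these too. Lemma 4.2, with $T=O(\ell)=o(L)$, now gives (∗).

**Step 4: counting.** Put $k=\lfloor n/(2L)\rfloor$. By (∗), each $g\in A'$ admits at least $(c_1L)^k$ sequences $0=i_0<i_1<\dots<i_k\le n/2$ for which all the pairs
$$(x_j,v_j):=\big(g_{i_{j-1}}^{-1}g_{i_j},\ g_{i_j}^{-1}u\big),\qquad1\le j\le k,$$
are $R$-readable. With $v_0=u$, we have $v_j=x_j^{-1}v_{j-1}$.

Insert letters at the cuts, working from right to left:
$$y_k=g_{i_k}^{-1}g,\qquad y_{j-1}=x_j\,t(x_j,v_j,y_j)\,y_j .$$
The resulting element $y_0$ lies in $B_{n+\tau k}$.

We bound the multiplicity of the map $(g,i_1,\dots,i_k)\mapsto y_0$. Given $y_{j-1}$ and $v_{j-1}$, Proposition 3.2(b) leaves at most $C_0R^r$ possibilities for $(x_j,y_j)$, and each of them determines $v_j$. The vector $v_0=u$ is fixed. So $y_0$ leaves at most $(C_0R^r)^k$ possibilities for $(x_1,\dots,x_k,y_k)$. This tuple determines $g=x_1\cdots x_ky_k$ and $i_j=|x_1|+\dots+|x_j|$.

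Using (5), we conclude that
$$\tfrac12n^{-J}\omega^n\,(c_1L)^k\le(C_0R^r)^k\,|B_{n+\tau k}|\ll(C_0R^r\omega^\tau)^k\,n^r\omega^n .$$
Here $L\asymp n^{1/2}$ and $R^r=O(n^{1/4})$. Thus $(c_3n^{1/4})^k\ll n^{J+r}$ for a constant $c_3>0$. This is impossible, because $k\to\infty$. ∎

## 6. Exponential decay

We continue to assume (P) or $r\le2$. Let $\sigma_L$ be the uniform probability measure on $\Sigma_L$. It is symmetric.

**Lemma 6.1.** *Let $W$ be a nontrivial $\mathbb Q$-irreducible representation. The norm of the averaging operator of $\sigma_L$ on $\ell^2(W_{\mathbb Q}\setminus\{0\})$ is rapidly decreasing in $L$.*

*Proof.* Write $\rho$ for this representation, and define $\mathcal M$ as in §5. Decompose $W_{\mathbb R}=\bigoplus_jW_j$ into real irreducible summands. The kernel of the projection $W_{\mathbb Q}\to W_j$ is a proper $\Gamma$-invariant rational subspace, hence zero. So
$$H(v)=\prod_j\|v^{(j)}\|$$
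is positive on $W_{\mathbb Q}\setminus\{0\}$, where $v^{(j)}$ is the component of $v$ in $W_j$. We first show that
$$\beta_L:=\sup_{v\in W_{\mathbb Q}\setminus\{0\}}\sigma_L\{g:H(gv)\le H(v)\}$$
is rapidly decreasing.

Put $\ell=\lceil\sqrt L\rceil$. Fix $j$, a unit vector $w\in W_j$, and a large constant $C_1$. Call $g\in\Sigma_L$ *exceptional* if $\|gw\|<e^{-C_1\ell}\|g\|_{W_j}$. Write $g=xy$ with $x\in\Sigma_{L-\ell}$ and $y\in\Sigma_\ell$.

For each $x$, the singular value decomposition gives a unit functional $\varphi$ on $W_j$ with $\|xw'\|\ge\|x\|_{W_j}|\varphi(w')|$ for all $w'$. Consider the functional $\lambda(X)=\varphi(Xw)$ on $\mathcal M_{\mathbb R}$. It is nonzero because $W_j$ is irreducible. By compactness, $\|\lambda\|\gg1$ uniformly in $\varphi$ and $w$.

If $xy$ is exceptional, then $|\lambda(\rho(y))|\le e^{O(\ell)-C_1\ell}$. The $\rho(y)$ are integer matrices of norm $e^{O(\ell)}$. If those with $xy$ exceptional spanned $\mathcal M$, Cramer's rule would give $\|\lambda\|\le e^{O(\ell)-C_1\ell}$. This is false for large $C_1$. So for each $x$ they lie in a proper subspace. By (5), the exceptional set has measure
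$$O\big(L^r\,p_{\dim\mathcal M-1}(\ell)\big),$$
which is rapidly decreasing by Proposition 5.1.

Apply this to each component of $v$. We have $\|g\|_{W_j}\ge1$, since $g$ has determinant one on $W_j$. So outside a set of rapidly decreasing measure,
$$H(gv)\ge e^{-O(\ell)}\|g\|_W\,H(v).$$
By (2), the right side exceeds $H(v)$ for all but $e^{O(\ell)}$ elements $g$. As $|\Sigma_L|\ge\omega^L$, the sequence $\beta_L$ is rapidly decreasing.

The matrix $\mathsf P(v,v')=\sigma_L\{g:gv=v'\}$ is symmetric and stochastic. Let $\mathsf P_1$ retain only the entries with $H(v')\le H(v)$. Its row sums are at most $\beta_L$ and its column sums are at most $1$. The Schur test gives $\|\mathsf P_1\|\le\sqrt{\beta_L}$. Since $0\le\mathsf P\le\mathsf P_1+\mathsf P_1^{\mathsf T}$ entrywise, we get $\|\mathsf P\|\le2\sqrt{\beta_L}$. ∎

**Proof of Theorem A, and of sufficiency in Theorem C.** Let $\rho$ be the representation on $\bigoplus_{j=0}^D(\mathbb Q^d)^{\otimes j}$, and put $m=\dim\mathcal M$. A polynomial $f$ as in Theorem A is a linear function of $\rho(g)$, and it does not vanish on all of $\Gamma$. Its zeros in $\Gamma$ therefore lie in $\Gamma_E$ for a proper subspace $E\subset\mathcal M$. It suffices to bound $|\Gamma_E\cap B_n|$ uniformly over proper $E$ with $\Gamma_E\neq\emptyset$.

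Let $\mathbf G$ act on $\mathcal M$ by left multiplication, and decompose all exterior powers of $\mathcal M$ into $\mathbb Q$-irreducible summands. Let $\theta=\theta_L\le1$ be the largest of the norms in Lemma 6.1 for the nontrivial summands. It is rapidly decreasing in $L$.

A primitive Plücker vector of $E$ is not invariant, so it has a nonzero component $v$ in a nontrivial summand. If $\gamma E=E$, then $\gamma v=\pm v$. Hence
$$\sigma_L^{*k}\{\gamma:\gamma E=E\}\le2\theta^k . \tag{10}$$

For $\delta<m$, put $a_\delta(k)=\sup_{\dim E\le\delta}\sigma_L^{*k}(\Gamma_E)$. This is nonincreasing in $k$, and $a_0=0$. Let $x,x',y$ be independent with law $\sigma_L^{*k}$. If $\dim E\le\delta$, then Cauchy–Schwarz and (10) give
$$\sigma_L^{*2k}(\Gamma_E)^2\le\mathbb P\big(\rho(y)\in x^{-1}E\cap x'^{-1}E\big)\le2\theta^{2k}+a_{\delta-1}(k).$$
By induction, $a_\delta(2^\delta k)\le2\theta^{k/2^\delta}$. In particular, $a_{m-1}(2^mk)\le2\theta^{k/2^m}$.

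Write $n=2^mkL+j$ with $0\le j<2^mL$. Every element of $\Sigma_n$ is a product of one element of $\Sigma_j$ and $2^mk$ elements of $\Sigma_L$. By (5), there is $C_2$ independent of $L$ such that
$$|\Gamma_E\cap\Sigma_n|\le|\Sigma_j|\,|\Sigma_L|^{2^mk}\,a_{m-1}(2^mk)\ll_L\ \omega^n\Big(C_2L^r\theta_L^{\,4^{-m}}\Big)^{2^mk}.$$
Fix $L$ so large that the bracket is at most $1/2$. Then $|\Gamma_E\cap\Sigma_n|\ll\omega_1^n$ for some $\omega_1\in(1,\omega)$, uniformly in $E$. Sum over the spheres in $B_n$ and use $|B_n|\ge\omega^n$. ∎

## 7. Consequences

Let $\Lambda<\Gamma$ be infinite and not Zariski dense. The Lie algebra $\mathfrak h$ of its Zariski closure is rational, nonzero and proper, so it is not an ideal. Hence there are $X\in\mathfrak h$ and a functional $\varphi$ vanishing on $\mathfrak h$ such that $g\mapsto\varphi(\mathrm{Ad}(g)X)$ is not identically zero on $\mathbf G$. This function vanishes on $\Lambda$ and is a polynomial of degree at most $d$.

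Finite subgroups of $\Gamma$ have bounded order. So the conclusion of Theorem A gives a uniform exponential bound for all cosets of subgroups that are not Zariski dense. This proves **Corollary B(2)** and, together with (5), **necessity in Theorem C**.

**Proof of B(1).** The regular semisimple elements contain a nonempty Zariski open subset of $\mathbf G$. The torsion elements of $\Gamma$ have bounded order, so they lie in a proper subvariety. Finally, the characteristic polynomial of $g\in\mathrm{SL}_3(\mathbb Z)$ is reducible exactly when it has a root $\pm1$, that is, when $\det(g^2-1)=0$. ∎

**Proof of B(3).** Theorem A extends to polynomials $f$ that are nonzero on $\mathbf G^k$, by induction on $k$. Indeed, choose $h_2,\dots,h_k$ with $f(\,\cdot\,,h_2,\dots,h_k)\not\equiv0$. For all but an exponentially small proportion of $g_1\in B_n$, the polynomial $f(g_1,\,\cdot\,)$ is then nonzero on $\mathbf G^{k-1}$. Its degree is bounded, so the inductive hypothesis applies uniformly.

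A nontrivial word is not a law in $\mathbf G$, since $\mathbf G(\mathbb C)$ contains nonabelian free groups. Apply the extension to a nonzero entry of $w(g_1,\dots,g_k)-1$. ∎

**Proof of B(4).** Consider the pairs $(g,h)$ for which $\mathrm{Ad}\,g$ and $\mathrm{Ad}\,h$ generate the algebra spanned by $\mathrm{Ad}\,\mathbf G$. This condition is Zariski open, because it can be tested on words of length at most $(\dim\mathfrak g)^2$. It is nonempty, because $\mathbf G(\mathbb C)$ has a two-generator Zariski dense subgroup [T].

Suppose such a pair lies in $\Gamma^2$ and $g$ has infinite order. The Lie algebra of the Zariski closure of $\langle g,h\rangle$ is then a nonzero rational ideal, so it is all of $\mathfrak g$. Now apply B(1) and the two-variable form of Theorem A. ∎
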